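# Universality of the droplet condensation transition in Pirogov–Sinai models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a finite-range lattice model at low temperature, at a point where several phases coexist, and we fix the values of finitely many additive observables. We establish their local moderate deviations at the critical scale $N^{d^2/(d+1)}$ and we locate the transition at which droplets condense. For one observable, the transition follows the universal curve predicted by Biskup, Chayes and Kotecký, who proved it for the planar Ising model. Our results hold in every dimension $d\ge2$, for any number of phases, and without symmetry or correlation inequalities.

## 1 Introduction

A vapour at phase coexistence in a box of side $N$ can hold an excess of $v$ particles in two ways. It can spread them out, at a Gaussian cost of order $v^2/N^d$, or collect them in a droplet, at a surface cost of order $v^{(d-1)/d}$. The two costs are comparable when $v$ has order $N^{d^2/(d+1)}$. This competition was discussed by Binder and Kalos in [1]. In [2], Biskup, Chayes and Kotecký argue that its outcome is the same for generic systems at coexistence. The fraction $\lambda$ of the excess that goes into the droplet should minimize
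$$\Phi_\Delta(\lambda)=\lambda^{(d-1)/d}+\Delta(1-\lambda)^2,$$
where one parameter $\Delta$ carries all the dependence on the system. This fraction should therefore jump from $0$ to $2/(d+1)$ at
$$\Delta_c=\frac1d\Big(\frac{d+1}2\Big)^{(d+1)/d},$$
and droplets of intermediate size should never occur.

For the Ising model, deviations away from the critical scale are studied by Dobrushin and Shlosman in [12] and by Ioffe and Schonmann in [16]. In [3], Biskup, Chayes and Kotecký prove their prediction for the planar Ising model, and they conjecture that this universality extends to a much larger class of models. There are analogous theorems for mean-field free energy functionals [9], and numerical evidence for other systems [23]. To our knowledge, the conjecture has remained open for general short-range models. One obstacle is the droplet cost. In dimension $d\ge3$, the Wulff construction was obtained for ferromagnetic Ising and Potts models by Bodineau [4] and by Cerf and Pisztora [10] (see the survey [5]), and for one model without spin-flip symmetry by Bodineau and Presutti [6].

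In this paper, we prove the conjecture for the Pirogov–Sinai class in every dimension. We also treat several simultaneous constraints, where the threshold becomes the boundary of a convex set.

The division of an excess between a Gaussian bulk and one large term with a stretched exponential tail is Nagaev's scheme [20]. Here the large terms are read from a skeleton, obtained by summing out small contours as in [11, 22]. The skeleton has a quasi-local energy that vanishes exactly in every stable phase. This allows us to cut and paste configurations without any symmetry, and to carry out the covering and minimal-section arguments of [4, 10]. Intermediate droplets are excluded following the idea of [3].

Section 2 contains the statements, and Section 3 constructs the surface tension. Section 4 gives the tail estimates for the skeleton and a conditional local limit theorem. These are combined in Section 5.

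## 2 Setting and main results

### 2.1 Model

Fix $d\ge2$ and a finite set $S$ of spins. On $\mathbb Z^d$ and on $\mathbb T=(\mathbb Z/N\mathbb Z)^d$, distances, diameters and connectedness refer to the supremum norm. We write $A^+$ for the set of sites within distance $1$ of $A$. Let $h_x(\sigma)$ be a fixed real function $h$ of the spins in $\{x\}^+$, with the inverse temperature included. The Gibbs measure $\mathbb P_N$ on $S^{\mathbb T}$ is proportional to $\exp(-\sum_xh_x(\sigma))$.

Fix a set $Q_0\subset S$ of reference spins, and let $e_q$ be the value of $h$ on the constant configuration $q\in Q_0$. A site $x$ is *$q$-correct* if $\sigma\equiv q$ on $\{x\}^+$. Let $R_q(\sigma)$ be the set of such sites, and $\Gamma(\sigma)$ the set of *incorrect* sites, which are $q$-correct for no $q\in Q_0$. We assume the Peierls condition
$$\sum_{x\in\Gamma(\sigma)}\big(h_x(\sigma)-\min_qe_q\big)\ge\rho\,|\Gamma(\sigma)|\tag{1}$$
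for every $\sigma$ equal to some $q\in Q_0$ outside a finite set, where $\rho$ is large enough in terms of $d$ and $|S|$. By periodic extension, (1) also holds on $\mathbb T$.

This is the usual Pirogov–Sinai setting. Take any finite-range Hamiltonian with finitely many periodic ground states obeying the Peierls condition, and add a small finite-range perturbation. At low temperature it has the above form, once sites are grouped into blocks.

A *contour* is a finite component $\gamma$ of $\Gamma(\sigma)$, together with its spins. We recall some facts from [15, Chapter 7].

- In each component of $\gamma^c$, the sites adjacent to $\gamma$ are correct with a common label. The label of the unbounded component is the *type* of $\gamma$.
- The bounded components with label $p$ form $\mathrm{Int}_p\gamma$, and $V(\gamma)=\gamma\cup\bigcup_p\mathrm{Int}_p\gamma$ is the *hull*. Two hulls are nested or disjoint.
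- To *erase* $\gamma$ is to set all spins of $V(\gamma)$ equal to its type. This does not affect the contours outside $V(\gamma)$.
- Whether $\gamma$ is a contour depends only on the spins within distance $2$ of it.

We set $K=\lceil4d\log N\rceil$. On $\mathbb T$, only components of diameter at most $K$ are called contours.

### 2.2 Phases and interfaces

We first recall the description of the pure phases. Let $Z_q(\Lambda)$ be the sum of $\exp(-\sum_{x\in\Lambda}h_x)$ over the configurations that equal $q$ outside a finite set and whose contours satisfy $V(\gamma)^+\subset\Lambda$. Then
$$Z_q(\Lambda)=e^{-e_q|\Lambda|}\sum\prod_\gamma w(\gamma),\qquad w(\gamma)=e^{-\sum_{x\in\gamma}(h_x-e_q)}\prod_p\frac{Z_p(\mathrm{Int}_p\gamma)}{Z_q(\mathrm{Int}_p\gamma)}.\tag{2}$$
The sum runs over families of contours of type $q$, at mutual distance at least $2$, with $V(\gamma)^+\subset\Lambda$. The outermost contours have the same law in this polymer gas as in the spin model. Put $\alpha=\rho/2$. The following result is due to Pirogov and Sinai [21] and Zahradník [22]; see also [7].

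**Theorem 1** (Pure phases). *For each $q\in Q_0$, there is a translation-invariant family of contours of type $q$, all satisfying $w(\gamma)\le e^{-\alpha|\gamma|}$, with the following property. Let $\tilde g_q$ be the free energy per site obtained by keeping only these contours in (2), and let $a_q=\tilde g_q-\min_p\tilde g_p$. Then the family contains every contour of type $q$ with $a_q\operatorname{diam}\gamma\le1$. If $a_q=0$, the boundary condition $q$ yields a translation-invariant Gibbs measure $\mu_q$.*

Let $Q=\{q:a_q=0\}$ be the set of stable phases. We assume $|Q|\ge2$ and single out one phase $0\in Q$. A contour of type $q$ is *regular* if $a_q\operatorname{diam}\gamma\le1$. In particular, all contours of stable type are regular.

In (7) below, we define the free energy per unit area $\tau(A)$ of an interface pinned along the equator of a cube $A$. The interface separates $p,q\in Q$, and its normal $\nu$ points from $p$ to $q$.

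**Proposition 2** (Surface tension). *As the side of $A$ tends to infinity, $\tau(A)$ converges to a finite limit $\tau_{pq}(\nu)=\tau_{qp}(-\nu)$, uniformly over cubes with normal $\nu$. The positively homogeneous extension of $\tau_{pq}$ is convex.*

Let $\mathcal P$ be the set of functions $u:\mathbb R^d\to Q$ such that $\{u=q\}$ has finite volume and perimeter for each $q\ne0$. With $\Sigma_u$ the jump set of $u$, define
$$I(u)=\int_{\Sigma_u}\tau_{u^-u^+}(\nu)\,d\mathcal H^{d-1}.$$

### 2.3 Condensation

Let $f_x(\sigma)\in\mathbb Z^k$ be a fixed function $f$ of the spins in $\{x\}^+$, and let $M=\sum_{x\in\mathbb T}f_x$. For instance, $M$ may count the particles of $k$ species. Put
$$m_q=\mu_q(f)-\mu_0(f),\qquad\chi=\sum_{x\in\mathbb Z^d}\mathrm{Cov}_{\mu_0}(f_0,f_x),\qquad z(u)=\int m_{u(x)}\,dx.$$
We make two nondegeneracy assumptions.

- **(H1)** $m_q\neq0$ for $q\in Q\setminus\{0\}$.
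- **(H2)** The vectors $\sum_x(f_x(\sigma)-f_x(0))$, for $\sigma$ equal to $0$ outside a finite set, generate $\mathbb Z^k$.

We shall see that $\chi$ is positive definite. Write $\langle x,y\rangle=x\cdot\chi^{-1}y$ and $\|x\|^2=\langle x,x\rangle$. Let $L=N^{d/(d+1)}$, fix $y\in\mathbb R^k$, and take $j_N\in\mathbb Z^k$ with
$$j_N=N^d\mu_0(f)+L^d(y+o(1)).$$

**Theorem 3** (Local moderate deviations).
$$\frac1{L^{d-1}}\log\mathbb P_N(M=j_N)\xrightarrow[N\to\infty]{}-J(y),\qquad J(y)=\inf_{u\in\mathcal P}\Big\{I(u)+\tfrac12\|y-z(u)\|^2\Big\}.$$

The *skeleton* $\eta$ of $\sigma\in S^{\mathbb T}$ is obtained by erasing the regular contours of $\sigma$. The *droplets* are the components of $\mathbb T\setminus R_0(\eta)$, and the rescaled excess that they carry is
$$Y=L^{-d}\sum_{x\notin R_0(\eta)}\big(f_x(\sigma)-\mu_0(f)\big).$$
Outside the droplets, every component of $\Gamma(\sigma)$ has diameter at most $K$. Let $\mathcal G$ be the set of $y$ such that
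$$\langle y,z(u)\rangle\le(d+1)\big(I(u)/d\big)^{d/(d+1)}\big(\tfrac12\|z(u)\|^2\big)^{1/(d+1)}\quad\text{for all }u\in\mathcal P.$$
Below, "with high probability" refers to $\mathbb P_N(\,\cdot\mid M=j_N)$, and $\varepsilon>0$ is arbitrary.

**Theorem 4** (Condensation). *The set $\mathcal G$ is a closed convex neighbourhood of $0$, and $J(y)<\frac12\|y\|^2$ exactly when $y\notin\mathcal G$. There is $\kappa=\kappa(y)>0$ such that, with high probability:*

*(i) every droplet has at least $\kappa L^d$ sites;*

*(ii) if $y$ is in the interior of $\mathcal G$, there is no droplet;*

*(iii) if $y\notin\mathcal G$, there is a droplet, and*
$$\langle Y,y\rangle\ge\tfrac12\|y\|^2-J(y)-\varepsilon,\qquad\|Y\|^2\ge\tfrac2{d+1}\langle Y,y\rangle-\varepsilon.$$

**Theorem 5** (Universal curve). *Let $k=1$ and $y>0$, and suppose that some $m_q$ is positive. Then $w_*=\inf\{I(u):z(u)=1\}$ lies in $(0,\infty)$, and*
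$$J(y)=w_*\,y^{(d-1)/d}\min_{[0,1]}\Phi_\Delta,\qquad\Delta=\frac{y^{(d+1)/d}}{2\chi w_*}.$$
*Moreover, with high probability:*

*(i) if $\Delta<\Delta_c$, there is no droplet;*

*(ii) if $\Delta>\Delta_c$, then $|Y-\lambda_\Delta y|\le\varepsilon$, where $\lambda_\Delta$ is the unique minimizer of $\Phi_\Delta$;*

*(iii) if $\Delta>\Delta_c$ and $Q=\{0,1\}$, there is exactly one droplet. After rescaling by $1/L$, it differs by volume at most $\varepsilon$ from a homothetic copy, of volume $\lambda_\Delta y/m_1$, of the Wulff shape*
$$W=\{x:x\cdot\nu\le\tau_{10}(\nu)\text{ for all }\nu\}.$$

*Remark.* As $\Delta\downarrow\Delta_c$, one has $\lambda_\Delta\downarrow2/(d+1)$. For $d=2$, we recover the constants of [3]. With three or more phases, the optimal $u$ may contain several of them, but this only affects the value of $w_*$.

*Remark.* We do not describe the conditioned measure for $y\in\partial\mathcal G$. For the planar Ising model, [3] covers all subcritical temperatures and controls the shape in Hausdorff distance. We obtain neither of these refinements here.

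## 3 Proofs: interfaces

The constants $C,c>0$ may change from line to line and do not depend on $N$. Adding a constant to $h$, we assume $\min_q\tilde g_q=0$.

### 3.1 An effective energy

Suppose that the contours in (2) have complex weights of modulus at most $2e^{-\alpha|\gamma|}$. By the cluster expansion [17], the logarithm of the sum in (2) is $\sum_{X\subset\Lambda}\phi_q(X)$. Here $X$ is finite and connected, and $\phi_q(X)$ collects the clusters whose sets $V(\gamma)^+$ have union $X$. The $\phi_q(X)$ are analytic in the weights and, as $\rho$ is large,
$$\sum_q\sum_{X\ni x}|\phi_q(X)|\,e^{\operatorname{diam}X}\le1.\tag{3}$$
The same holds on $\mathbb T$.

From now on, $\phi_q$ refers to the gas of regular contours on $\mathbb Z^d$ with weights $w$. Its free energy is $g_q=e_q-\sum_{X\ni0}\phi_q(X)/|X|$. Since the weights are positive, $g_q\ge a_q$. Moreover, $g_q=0$ for $q\in Q$, and $e_q\ge-1$ for all $q$.

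For any configuration $\eta$, define
$$U_x(\eta)=\begin{cases}h_x(\eta),&x\in\Gamma(\eta),\\[2pt] g_q+\displaystyle\sum_{X\ni x,\ X\cap\Gamma(\eta)\ne\emptyset}\frac{\phi_q(X)}{|X|},&x\in R_q(\eta).\end{cases}$$
This vanishes on the constant configurations $q\in Q$. By (3),
$$|U_x(\eta)-U_x(\eta')|\le Ce^{-\operatorname{dist}(x,\{\eta\ne\eta'\})}.\tag{4}$$
On $\mathbb T$, we use the periodic extension of $\eta$ and set $E(\eta)=\sum_{x\in\mathbb T}U_x(\eta)$.

Let $D(\eta)$ be the complement of $\bigcup_{q\in Q}R_q(\eta)$. Put $c_0=\min(1,\min_{q\notin Q}a_q/2)$ and
$$\pi(\eta,V)=\alpha|\Gamma(\eta)\cap V|+\tfrac12\sum_qa_q|R_q(\eta)\cap V|.$$

**Lemma 6** (Energy). *Let $\xi$ be obtained from $\eta$ in one of two ways:*

*(a) by erasing finitely many contours, whose hulls have union $V$;*

*(b) on $\mathbb T$, by setting the spins of $V$ to $0$, where $V$ is $\mathbb T$ or a component of $\mathbb T\setminus R_0(\eta)$.*

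*Then, with $G=\Gamma(\eta)\cap V$,*
$$\sum_x\big(U_x(\eta)-U_x(\xi)\big)\ge\pi(\eta,V)+|G|+c_0|D(\eta)\cap V|-\sum_qg_q|R_q(\xi)\cap V|.$$

*Proof.* We have $\Gamma(\xi)=\Gamma(\eta)\setminus V$, and the sites of $V$ adjacent to $V^c$ belong to $G$. So a connected set $X$ that avoids $G$ lies either in $V\setminus G$, where it contributes to neither energy, or in $V^c$, where it contributes equally to both. By (3), the sets meeting $G$ contribute at most $2|G|$ in total.

By (1), $\sum_{x\in G}h_x(\eta)\ge(\rho-1)|G|$. Hence the left-hand side is at least
$$(\rho-3)|G|+\sum_qa_q|R_q(\eta)\cap V|-\sum_qg_q|R_q(\xi)\cap V|,$$
which suffices since $\rho$ is large. ∎

### 3.2 Erasing, cutting and gluing

For a finite set $B$, call $\eta$ *$B$-sparse* if each of its regular contours of diameter at most $K$ meets $B$. Thus the skeletons are the $\emptyset$-sparse configurations on $\mathbb T$. We take $K\ge\max_{q\notin Q}1/a_q$, and on $\mathbb Z^d$ we also allow $K=\infty$.

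**Lemma 7** (Erasing).

*(i) Fix $\xi$ and a finite set $\Lambda$. Consider the $B$-sparse $\eta$ from which $\xi$ is obtained by erasing regular contours with hulls in $\Lambda$. Then*
$$\sum_\eta e^{-\sum_x(U_x(\eta)-U_x(\xi))}\le\exp\big(C|B|+|\Lambda|e^{-K}\big).$$

*(ii) Summing over all $B$-sparse $\eta$ on $\mathbb T$,*
$$\sum_\eta e^{-E(\eta)+c_0|D(\eta)|}\le\sum_\eta e^{-\pi(\eta,\mathbb T)}\le Ce^{C|B|}.\tag{5}$$

*Proof.* (i) We build a random configuration from $\xi$ by visiting the sites of $\Lambda$ in a fixed order. If the current site $x$ is incorrect, we move on. If it is $q$-correct, call *permitted* a contour $\gamma$ of type $q$ with $x\in V(\gamma)$ that meets $B$ or has diameter above $K$. If $x$ lies in the hull of a previously inserted contour, we also permit all non-regular contours of type $q$ with $x\in V(\gamma)$.

We choose each permitted $\gamma$ with probability $e^{-\alpha|\gamma|}$, insert it with constant interiors, and repeat at $x$. If it does not fit, we abort. With the remaining probability, we move on.

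Since $\rho$ is large, the sum of $e^{-\alpha|\gamma|}$ over contours with $x\in V(\gamma)$ and diameter at least $r$ is at most $e^{-r}/10$. So we move on with probability at least
$$\exp\big(-\tfrac15(e^{-\operatorname{dist}(x,B)}+e^{-K}+e^{-1/a_q})\big),$$
where the last term is present only inside an inserted hull.

Each $\eta$ in the sum is produced by inserting, at each $x$, the missing contours whose hulls contain $x$, from the outermost inwards. Then $x$ has its final label when we leave it. As $e^{-1/a}\le a$, the probability of producing $\eta$ is at least
$$\exp\big(-\pi(\eta,V)-C|B|-|\Lambda|e^{-K}\big).$$
These probabilities sum to at most $1$. Finally, an erased regular contour of unstable type has bounded diameter and meets $B$. So the negative term in Lemma 6 is at most $C|B|$, and (i) follows.

(ii) The first inequality is Lemma 6. For the second, erase all contours of $\eta$. In the resulting $\xi$, every component of $\Gamma(\xi)$ has diameter above $K$. Either $\xi$ is constant, or it is determined by $\Gamma(\xi)$ and the spins there. Hence $\sum_\xi e^{-\alpha|\Gamma(\xi)|}\le|Q_0|+\exp(N^de^{-K})\le C$. Now run the same construction from $\xi$, with non-regular contours permitted everywhere. ∎

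A *marked cube* is a closed Euclidean cube $A$, in any position and orientation, together with a face normal $\nu$ and a pair $p\ne q$ in $Q$. Its *flat configuration* $\omega$ equals $p$ behind the mid-plane orthogonal to $\nu$, and $q$ in front of it. All sites on the plane are assigned to the same side.

From any site outside $A$, there is a ray parallel to a coordinate axis that avoids $A$ and on which $\omega$ is constant. (Beyond a face with normal $e\perp\nu$, use that $\sum_ie_i\nu_i=0$ has both a nonnegative and a nonpositive term.) Suppose that $\eta=\omega$ outside $A$, and let $\gamma$ be a contour of $\eta$. Following these rays, we see that all spins of $V(\gamma)\setminus A$ equal the type of $\gamma$. Therefore
$$\gamma\subset A^+,\text{ and erasing }\gamma\text{ changes no spin outside }A.\tag{6}$$
In particular, $\omega$ has no contour.

When $\eta$ equals a reference configuration $\xi$ outside a set $A$, put
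$$\mathcal E_A(\eta)=\sum_{x\in A}U_x(\eta)+\sum_{x\notin A}\big(U_x(\eta)-U_x(\xi)\big).$$
For a marked cube of side $n$, the reference is $\omega$. Let $\mathcal I(A)$ be the set of configurations that equal $\omega$ outside $A$ and have no regular contour. Define
$$Z(A)=\sum_{\eta\in\mathcal I(A)}e^{-\mathcal E_A(\eta)},\qquad\tau(A)=-n^{1-d}\log Z(A).\tag{7}$$

We have $|\tau(A)|\le C$ for large $n$. The upper bound comes from the term $\eta=\omega$. For the lower bound, copy $\eta|_A$ into a torus of side $\lceil10dn\rceil$ filled with $0$. By (4), this changes the energy by $O(n^{d-1})$. Then apply (5), with $B$ a bounded neighbourhood of the boundary of $A$.

**Lemma 8** (Cutting). *Let $(A,\xi)$ be a marked cube with its flat configuration, or a subset of $\mathbb T$ with a constant configuration in $Q$. Given $\eta$, let $\eta^A$ equal $\eta$ on $A$ and $\xi$ elsewhere. Put $\partial A=A^+\cap(A^c)^+$ and*
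$$b_A=\sum_{x\in\partial A}\ \sum_{x':\,\eta_{x'}\ne\xi_{x'}}e^{-|x-x'|/2}.$$
*Then $|\sum_{x\in A}U_x(\eta)-\mathcal E_A(\eta^A)|\le Cb_A$. Moreover, there is a set $B_A$, within distance $5$ of $\partial A$ and with $|B_A|\le Cb_A$, such that every contour of $\eta^A$ avoiding $B_A$ is a contour of $\eta$.*

*Proof.* By (4), the error is at most $C\sum e^{-|x-x'|}$, summed over pairs with exactly one point in $A$ and $\eta_{x'}\ne\xi_{x'}$. A shortest path between such points meets $\partial A$, which gives the first claim.

The contours of $\eta^A$ lie in $A^+$, by (6) in the flat case. We can therefore take for $B_A$ the $2$-neighbourhood of $\{x'\notin A:\operatorname{dist}(x',A)\le3,\ \eta_{x'}\ne\xi_{x'}\}$. ∎

For the next lemma, let $u:\mathbb R^d\to Q$ be polyhedral and let $\xi_x=u(x/\ell)$. We consider two situations.

- **(a)** Outside a compact subset of the interior of a marked unit cube $A'$, the function $u$ is flat. The $F_i$ are its facets in $A'$, and $\mathcal E=\mathcal E_{\ell A'}$.
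- **(b)** The function $u$ vanishes outside a bounded set, $\ell=L$, and $\xi$ is viewed on $\mathbb T$. The $F_i$ are all the facets of $u$, and $\mathcal E=E$.

**Lemma 9** (Gluing). *For each $i$, let $A_i$ be a marked cube of large side $n$, with the normal and labels of $F_i$. For $\ell$ large enough, there are a family $\mathcal N$ of configurations and a set $B$ with $|B|\le Cn^{-1/2}\ell^{d-1}$ such that*
$$\sum_{\eta\in\mathcal N}e^{-\mathcal E(\eta)}\ge\exp\Big(-\ell^{d-1}\Big[\sum_i|F_i|\,\tau(A_i)+Cn^{-1/2}\Big]\Big).$$
*Every regular contour of each $\eta\in\mathcal N$ meets $B$. Each $\eta$ differs from $\xi$ only within distance $Cn$ of the $\ell F_i$ and, in situation (a), only inside $\ell A'$. The bounds are uniform under rigid motions of $u$ that preserve the normals.*

*Proof.* Along each $\ell F_i$, place lattice translates of $A_i$ with centres within distance $\sqrt d$ of the facet. Call these tiles $T_t$, with flat configurations $\omega_t$. We keep them at mutual distance at least $\sqrt n$ and far from the edges of the facets. They can cover all but a fraction $O(n^{-1/2})$ of the area. In the $\sqrt n$-neighbourhood of $T_t$, the configurations $\xi$ and $\omega_t$ differ only within bounded distance of the mid-plane.

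Let $\mathcal N$ consist of the configurations that equal some $\eta_t\in\mathcal I(T_t)$ on each $T_t$, and $\xi$ elsewhere. Let $B$ contain a bounded neighbourhood of the equator of each tile, and the sites of $\Gamma(\xi)$ outside the tiles. In situation (a), we keep only the part in $(\ell A')^+$, as (6) allows. A contour avoiding $B$ lies in a single $T_t^+$ and is a contour of $\eta_t$, so it is not regular.

By (4),
$$\sum_x\big(U_x(\eta)-U_x(\xi)\big)=\sum_t\Big[\mathcal E_{T_t}(\eta_t)-\sum_{x\in T_t}U_x(\xi)+O(n^{d-2})\Big].$$
Indeed, each site is at distance at least $\sqrt n/2$ from all tiles but one, so the interaction between tiles is $O(1)$ per tile. Replacing $\xi$ by $\omega_t$ around $T_t$ then creates errors that decay exponentially with the distance to the equator, and a further $O(1)$.

Finally, (4) gives $\mathcal E(\xi)-\sum_t\sum_{x\in T_t}U_x(\xi)=O(n^{-1/2}\ell^{d-1})$. Sum over the $\eta_t$ and use $|\tau(A_i)|\le C$. ∎

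### 3.3 Surface tension – Proposition 2

In situation (a), erasing all regular contours maps $\mathcal N$ into $\mathcal I(\ell A')$, by (6). So Lemma 7(i) with $K=\infty$ gives, for large $\ell$,
$$\tau(\ell A')\le\sum_i|F_i|\,\tau(A_i)+Cn^{-1/2}.$$
Take $u$ flat. Then the upper limit of $\tau$ over large cubes is at most $\tau(A)+Cn^{-1/2}$ for every cube $A$ of large side $n$. This proves the uniform convergence. The symmetry is part of the definition.

Next, let $v_1,v_2$ be linearly independent. In most of $A'$, replace the plane with normal direction $v_1+v_2$ by a fine staircase whose faces have normal directions $v_1$ and $v_2$. In the limit, we obtain $\tau_{pq}(v_1+v_2)\le\tau_{pq}(v_1)+\tau_{pq}(v_2)$. Applying this twice gives $\tau_{pq}(v_2)\le\tau_{pq}(v_1)+\tau_{pq}(-v_1)+\tau_{pq}(v_2)$, which settles the collinear case. ∎

## 4 Interlude

### 4.1 The law of the skeleton

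The configurations with skeleton $\eta$ are obtained as follows. In each $R_q(\eta)$, insert mutually external regular contours of type $q$ and diameter at most $K$, with $V(\gamma)^+\subset R_q(\eta)$ and arbitrary interiors. So the sum over each $R_q(\eta)$ has the form (2), restricted to these contours.

A connected set that meets both $R_q(\eta)$ and its complement meets $\Gamma(\eta)$. By (3), the sets $X$ of diameter above $K$ contribute $O(N^de^{-K})=o(1)$. Hence, uniformly in $\eta$,
$$\mathbb P_N(\eta)=(1+o(1))\,e^{-E(\eta)}/\mathcal Z_N,\qquad1-o(1)\le\mathcal Z_N\le C.\tag{8}$$
The bounds on the normalization come from the term $\eta\equiv0$ and from (5).

Let $\mathcal S_\Theta$ be the set of skeletons with $|D(\eta)|\le\Theta L^{d-1}$ and $|R_0(\eta)|\ge N^d/2$. From now on, constants may depend on $\Theta$ and $y$. The neighbours of $R_0(\eta)$ are incorrect, so the isoperimetric inequality gives $|\mathbb T\setminus R_0(\eta)|\le CL^d$ on $\mathcal S_\Theta$.

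On the continuous torus of side $N/L$, let $u_\eta(x)=q$ if $\lfloor Lx\rfloor\in R_q(\eta)$ with $q\in Q$, and $u_\eta(x)=0$ otherwise. Put $z(\eta)=z(u_\eta)$.

### 4.2 Tail estimates

We use the basic theory of sets of finite perimeter [18] and the density theorem of Braides, Conti and Garroni [8]. The latter says that a finite partition of a cube, with finite perimeter, is an $L^1$ limit of polyhedral partitions along which all continuous surface energies converge.

Truncate along the boundary of a suitable large cube, both before and after applying this theorem. Since $\tau$ is continuous, we obtain:

**(A)** Every $u\in\mathcal P$ is an $L^1$ limit of polyhedral $u_n$ of bounded support, with $I(u_n)\to I(u)$ and $\mathcal H^{d-1}(\Sigma_{u_n})\to\mathcal H^{d-1}(\Sigma_u)$.

**Proposition 10** (Lower bound). *For $u\in\mathcal P$ and $\varepsilon>0$, there is $\Theta$ such that, for large $N$,*
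$$\mathbb P_N\Big(\eta\in\mathcal S_\Theta,\ \max_{q\ne0}\big||\{u_\eta=q\}|-|\{u=q\}|\big|\le\varepsilon\Big)\ge e^{-L^{d-1}(I(u)+\varepsilon)}.$$
*Consequently, with $c$ independent of $u$,*
$$I(u)\ge c\,|\{u\ne0\}|^{(d-1)/d}.\tag{9}$$

*Proof.* By (A), we may assume that $u$ is as in situation (b). Apply Lemma 9 with $n$ large, and replace each member of $\mathcal N$ by its skeleton. This changes $O(K^d|B|)=o(L^d)$ spins and adds at most $C|B|$ sites to $D$. Lemma 7(i) and (8) give the bound.

By isoperimetry, these skeletons satisfy $|D(\eta)|\ge cL^{d-1}|\{u_\eta\neq0\}|^{(d-1)/d}$. Comparing with (5) gives (9). ∎

The torus is much larger than the droplets, so the upper bound needs a concentration-compactness step. A sequence $\eta_N\in\mathcal S_\Theta$ has *profile* $(u^j)$, a finite or countable family in $\mathcal P$, if there are points $x_N^j$ with mutual distances tending to infinity such that
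$$u_{\eta_N}(x_N^j+\cdot)\to u^j\ \text{ in }L^1_{\rm loc},\qquad|\{u_{\eta_N}\ne0\}|\to\sum_j|\{u^j\ne0\}|.$$
In that case, $\sum_j\mathcal H^{d-1}(\Sigma_{u^j})\le C$ and $z(\eta_N)\to\sum_jz(u^j)$.

Every sequence has a subsequence with a profile. To see this, tile the rescaled torus by cubes of side between $1$ and $2$. Let $v_1\ge v_2\ge\cdots$ be the volumes of $\{u_{\eta_N}\ne0\}$ in these cubes. The Sobolev inequality gives $\sum_iv_i^{(d-1)/d}\le C$, so $\sum_{i>r}v_i\le Cr^{-1/d}$. Along a subsequence, the distance between any two numbered cubes stays bounded or diverges. Choose one centre in each group of cubes at bounded distance, and apply compactness in $BV$.

**Proposition 11** (Upper bound). *Suppose that $\eta_N\in\mathcal S_\Theta$ has profile $(u^j)$. Let $\delta_N\to0$ and*
$$\mathcal B_N=\{\eta\in\mathcal S_\Theta:|\{u_\eta\ne u_{\eta_N}\}|\le\delta_N\}.$$
*Let $F$ be a compact set, possibly empty, disjoint from $\overline{\Sigma_{u^1}}$, and put $F_N=L(x_N^1+F)$. Then*
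$$\limsup L^{1-d}\log\sum_{\eta\in\mathcal B_N}e^{-E(\eta)+c_0|D(\eta)\cap F_N|}\le-\sum_jI(u^j).$$

*Proof.* Fix a small $\varepsilon>0$. The constants $C$ below do not depend on it.

*Covering.* At almost every point of $\Sigma_{u^j}$, the function $u^j$ blows up to a flat one, the jump set has density $1$, and the integrand of $I$ has a Lebesgue point. By the Vitali–Morse covering theorem [19], we can choose finitely many disjoint marked cubes $A_i$, of sides $r_i\le\varepsilon$ and centred on the jump sets, such that:

- in $A_i$, the relevant $u^j$ differs from the flat function on a volume at most $\varepsilon^2r_i^d$;
- $\sum_ir_i^{d-1}\le C$ and $\sum_i\tau_ir_i^{d-1}\ge\sum_jI(u^j)-C\varepsilon$, where $\tau_i$ is the surface tension for the marking of $A_i$;
- the area of the jump sets outside the *inner cubes*, the open concentric cubes of sides $(1-3\varepsilon)r_i$, is at most $C\varepsilon$.

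For small $\varepsilon$, the cubes stay away from $F$. By (A), approximate the finitely many $u^j$ involved by polyhedral functions of bounded support, with error at most $\varepsilon^2\min_ir_i^d$ in volume. By lower semicontinuity of area, we may keep the third property.

Translate by $x_N^j$ and dilate by $L$. This places the cubes in $\mathbb T$. It also turns the polyhedral functions into one $Q$-valued configuration $\zeta$, equal to $0$ away from their supports. The set $\Gamma(\zeta)$ has at most $C\varepsilon L^{d-1}$ sites outside the inner cubes.

*Choice of sections.* Let $\eta\in\mathcal B_N$. Call a site of the $i$th cube *bad* if $\eta$ differs there from $\zeta$ or from the flat configuration $\omega_i$. For large $N$, there are at most $3\varepsilon^2(r_iL)^d$ bad sites. By averaging over the integer sides in $[(1-2\varepsilon)r_iL,(1-\varepsilon)r_iL]$, we find a concentric cube $\hat A_i$ with
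$$\sum_{x\in\partial\hat A_i}\ \sum_{x'\text{ bad}}e^{-|x-x'|/2}\le C\varepsilon(r_iL)^{d-1}.$$
Partition $\mathbb T$ into the cubes $\hat A_i$, with references $\omega_i$, and the sets $O_q=\{\zeta=q\}\setminus\bigcup_i\hat A_i$, with references $q\in Q$. We claim that these regions satisfy
$$\sum_Ab_A\le C\varepsilon L^{d-1}.\tag{10}$$
For the cubes, this follows from their choice, since sites outside the original cubes contribute $o(1)$.

Now let $x\in\partial O_q$. Either $x\in\Gamma(\zeta)$, which happens for at most $C\varepsilon L^{d-1}$ such sites, or $x$ is $q$-correct in $\zeta$ and lies in some $\partial\hat A_i$. In the second case, a site $x'$ with $\eta_{x'}\ne q$ is bad, lies outside the original cube, or has $\zeta_{x'}\ne q$. Sites of the last kind contribute at most $Ce^{-\operatorname{dist}(x,\Gamma(\zeta))/4}$, and the sum of this over $x$ is at most $C\varepsilon L^{d-1}$. This proves (10).

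*Summation.* By Lemma 8,
$$E(\eta)\ge\sum_A\mathcal E_A(\eta^A)-C\varepsilon L^{d-1},$$
and each $\eta^A$ is $B_A$-sparse, with $\sum_A|B_A|\le C\varepsilon L^{d-1}$. Also,
$$|D(\eta)\cap F_N|\le\sum_q|D(\eta^{O_q})|+C\varepsilon L^{d-1}.$$
There are polynomially many choices for the $\hat A_i$. Since $\sum_A|\partial A|\le CL^{d-1}$, there are at most $\exp(C\varepsilon\log(1/\varepsilon)L^{d-1})$ choices for the $B_A$.

Fix these choices. The pieces $\eta^A$ determine $\eta$, so we may sum over them separately. For $A=O_q$, we have $\mathcal E_A=E$, and (5) bounds the sum by $Ce^{C|B_A|}$. For $A=\hat A_i$, erase all regular contours. By (6) and Lemma 7(i), the sum is at most $e^{C|B_A|+1}Z(\hat A_i)$. Apply Proposition 2 and let $\varepsilon\to0$. ∎

### 4.3 A conditional local limit theorem

**Proposition 12.** *The matrix $\chi$ is positive definite. Uniformly over $\eta\in\mathcal S_\Theta$, for large $N$:*

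*(i) $\log\mathbb P_N(M=j_N\mid\eta)=-L^{d-1}\big(\frac12\|y-z(\eta)\|^2+o(1)\big)$;*

*(ii) if $\eta'$ is obtained by setting a droplet $V$ of $\eta$ to $0$, and $G=\Gamma(\eta)\cap V$, then*
$$\mathbb P_N(M=j_N\mid\eta)\le2e^{C(|V|+K^d|G|)/L}\,\mathbb P_N(M=j_N\mid\eta');$$

*(iii) $\mathbb P_N(|Y-z(\eta)|>\varepsilon\mid\eta)\le\exp(-L^dK^{-5d})$.*

*Proof. Analyticity.* Replace $h$ by $h-t\cdot f$, with $t\in\mathbb C^k$ and $|t|\le cK^{-d}$. The hulls of inserted contours have $O(K^d)$ sites, so their weights grow by a factor at most $2$ in modulus. By the cluster expansion, for every skeleton,
$$\psi_\eta(t):=\log\mathbb E_N[e^{t\cdot M}\mid\eta]=\sum_q|R_q(\eta)|\,p_q(t)+r_\eta(t).\tag{11}$$
Here $p_q=N^{-d}\psi_{\eta\equiv q}$, all terms are analytic, $|p_q|\le C$, and $|r_\eta|\le C|\Gamma(\eta)|$. By Cauchy's estimates, each derivative costs a factor $CK^d$ on a smaller ball.

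Adding a small complex source at only two sites also changes the weights by a factor at most $2$, whatever the size of the contours. This expresses means and covariances as cluster sums, both under $\mu_q$ and given $\eta\equiv q$, for $q\in Q$. By (3), the two versions differ by $O(e^{-K})$, and covariances decay exponentially. Hence $\nabla p_q(0)=\mu_q(f)+O(e^{-K})$ and $\operatorname{Hess}p_0(0)\to\chi$.

It follows that, for $\eta\in\mathcal S_\Theta$ and $|t|\le2K^{-4d}$,
$$\nabla\psi_\eta(0)=N^d\mu_0(f)+L^d(z(\eta)+o(1)),\qquad\operatorname{Hess}\psi_\eta(t)=N^d(\chi+o(1)).\tag{12}$$

*Aperiodicity.* We use conditioning in the manner of [13]. By (H2), there is a fixed lattice cube $\Lambda_0$ such that the changes of $M$ produced by spins in $\Lambda_0$, in a background of $0$, generate $\mathbb Z^k$.

Take translates of $\Lambda_0$ whose $3$-neighbourhoods are disjoint and lie in $R_0(\eta)$. Call a translate *free* if $\sigma=0$ on the surrounding shell of width $3$. The spins inside a free translate do not affect the skeleton. So, given the spins outside all translates, the free ones are independent, each with the Gibbs law under boundary condition $0$. This remains true under a small real tilt $t$. Each free translate contributes a factor of modulus at most $e^{-c|s|^2}$ to the characteristic function of $M$ at $s\in[-\pi,\pi]^k$.

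A translate is free if no hull of an inserted contour meets its $3$-neighbourhood. The polymer gas is stochastically dominated by independent contours with probabilities $2e^{-\alpha|\gamma|}$. For independent contours, this event has probability at least $c$, and these events are independent for translates spaced $2K$ apart.

With constant spacing and $\eta\equiv0$, we get $\mathrm{Var}(s\cdot M\mid\eta)\ge c|s|^2N^d$, so $\chi$ is positive definite. With spacing $2K$, the tilted conditional law satisfies
$$\big|\mathbb E_t[e^{is\cdot M}\mid\eta]\big|\le\exp(-cN^dK^{-d}|s|^2).\tag{13}$$

*Conclusion.* Recall that $N^d=L^{d+1}$. By (12), the convex function $\psi_\eta(t)-t\cdot j_N$ attains its minimum at
$$t_\eta=L^{-1}\big(\chi^{-1}(y-z(\eta))+o(1)\big).$$
Tilt by $t_\eta$ and apply Fourier inversion, using (12) for $|s|\le K^{-4d}$ and (13) elsewhere. This gives
$$\mathbb P_N(M=j_N\mid\eta)\sim\frac{\exp(\psi_\eta(t_\eta)-t_\eta\cdot j_N)}{(2\pi N^d)^{k/2}\sqrt{\det\chi}},$$
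and (i) follows.

In (ii), $\eta'$ also belongs to $\mathcal S_\Theta$. By the minimality of $t_\eta$, the ratio of the two probabilities is at most $2\exp(\psi_\eta(t_{\eta'})-\psi_{\eta'}(t_{\eta'}))$. Since $f$ is bounded, $|p_q(t)|\le C|t|$ for real $t$. As in Lemma 6, only clusters meeting $G$ contribute to $r_\eta-r_{\eta'}$. This difference is thus bounded by $C|G|$ and vanishes at $0$, so it is at most $CK^d|t||G|$. This proves (ii).

For (iii), the sum of $f_x$ over the droplets satisfies (11) without the region $R_0(\eta)$. Its log-Laplace transform is therefore $O(L^d)$ on the same ball, and $\mathbb E_N[Y\mid\eta]=z(\eta)+o(1)$. Apply Chernoff's inequality with $|t|=K^{-4d}$. ∎

## 5 Proofs: condensation

### 5.1 Local moderate deviations – Theorem 3

The lower bound follows from Propositions 10 and 12(i).

For the upper bound, fix $\Theta$ with $c_0\Theta>\frac12\|y\|^2+1\ge J(y)+1$. By (5), the skeletons with $|D(\eta)|>\Theta L^{d-1}$ are negligible. For any other skeleton, isoperimetry gives a phase $q\in Q$ with $|\mathbb T\setminus R_q(\eta)|\le CL^d$. If $q\ne0$, then by (H1) the conditional mean of $M$ is at distance at least $cN^d$ from $j_N$. In that case, (11) and Chernoff's inequality give
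$$\mathbb P_N(M=j_N\mid\eta)\le\exp(-cN^dK^{-4d}).$$
So only $\mathcal S_\Theta$ matters.

Cut the rescaled torus into cubes of side about $\delta$, and replace $u_\eta$ by its most frequent value in each cube. By the Poincaré inequality, this changes $u_\eta$ on a volume at most $C\delta$. At most $C\delta^{-d}$ cubes receive a nonzero value, so there are at most $N^{C(\delta)}$ outcomes. Letting $\delta\to0$ slowly, we partition $\mathcal S_\Theta$ into $e^{o(L^{d-1})}$ classes of vanishing $L^1$ diameter.

Now take any nonempty sets $\mathcal A_N\subset\mathcal S_\Theta$. Choose $\eta_N\in\mathcal A_N$ in the class that contributes most to $\mathbb P_N(\mathcal A_N,M=j_N)$. Pass to a subsequence with profile $(u^j)$, and put $I_*=\sum_jI(u^j)$ and $z_*=\sum_jz(u^j)$. By Propositions 11 and 12(i), along this subsequence,
$$\limsup L^{1-d}\log\mathbb P_N(\mathcal A_N,M=j_N)\le-I_*-\tfrac12\|y-z_*\|^2.\tag{14}$$
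Approximate finitely many $u^j$ by (A) and translate them apart. This shows that
$$(I_*,z_*)\text{ is a limit of pairs }(I(u),z(u)),\ u\in\mathcal P.\tag{15}$$
Thus the right-hand side of (14) is at most $-J(y)$. Taking $\mathcal A_N=\mathcal S_\Theta$ proves the theorem. ∎

Call a profile *optimal* if $I_*+\frac12\|y-z_*\|^2=J(y)$. We have also proved the following selection principle.

**(S)** If $\mathbb P_N(\mathcal A_N\mid M=j_N)$ does not tend to $0$, then along a subsequence some $\eta_N\in\mathcal A_N$ has an optimal profile.

By Proposition 12(iii) and Theorem 3, $Y-z(\eta)\to0$ in conditional probability. So we may work with $z(\eta)$ in place of $Y$.

### 5.2 Condensation – Theorem 4

Dilating $u$ by a factor $s$ in volume multiplies $I(u)$ by $s^{(d-1)/d}$ and $z(u)$ by $s$. Hence $J(y)=\frac12\|y\|^2$ exactly when
$$\langle y,z(u)\rangle\le s^{-1/d}I(u)+\tfrac s2\|z(u)\|^2\quad\text{for all }u\text{ and all }s>0.$$
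Minimizing over $s$ gives the definition of $\mathcal G$. This set is an intersection of closed half-spaces, and it contains a neighbourhood of $0$ by (9).

(i) Let $\eta\in\mathcal S_\Theta$ have a droplet $V$ with $|V|<\kappa L^d$, and define $\eta'$ and $G$ as in Proposition 12(ii). Let $\eta^V$ equal $\eta$ on $V$ and $0$ elsewhere. Then $\eta^V$ is a skeleton, $\Gamma(\eta^V)=G$, and the pair $(\eta',\eta^V)$ determines $\eta$.

We have $|G|>K$. Otherwise, all components of $G$ would be contours. The outermost ones would have the type $0$ of the background and would be regular, which is impossible in a skeleton.

By isoperimetry, $|V|\le C|V|^{1/d}|G|\le C\kappa^{1/d}L|G|$. So, for small $\kappa$, the factor in Proposition 12(ii) is at most $2e^{|G|/2}$. Together with Lemma 6 and (8), this gives
$$\mathbb P_N(\eta,M=j_N)\le3e^{-K/2}\,e^{-\pi(\eta^V,\mathbb T)}\,\mathbb P_N(\eta',M=j_N).$$
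Sum over $\eta'$, and over $\eta^V$ using (5). The conditional probability that such a droplet exists in a skeleton of $\mathcal S_\Theta$ is at most $Ce^{-K/2}$.

(ii) Consider an optimal profile. For small $\delta>0$, we have $y+\delta z_*\in\mathcal G$. By (15),
$$0=I_*+\tfrac12\|z_*\|^2-\langle y,z_*\rangle\ge\delta\|z_*\|^2.$$
So $z_*=0$, and (S) shows that $z(\eta)\to0$ in conditional probability.

A droplet with at least $\kappa L^d$ sites forces $|D(\eta)|\ge cL^{d-1}$. By (5) and Proposition 12(i), the probability that this occurs together with $\eta\in\mathcal S_\Theta$, $|z(\eta)|\le\delta$ and $M=j_N$ is at most
$$\exp\big(-L^{d-1}[\,c_0c+\tfrac12\|y\|^2-C\delta-o(1)]\big).$$
For small $\delta$, this is negligible by Theorem 3. We conclude by (i).

(iii) For an optimal profile,
$$\langle y,z_*\rangle=I_*+\tfrac12\|z_*\|^2+\tfrac12\|y\|^2-J(y)\ge\tfrac12\|y\|^2-J(y)>0.$$
By (15), the function $s\mapsto s^{(d-1)/d}I_*+\frac12\|y-sz_*\|^2$ is minimal at $s=1$. Therefore
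$$\tfrac{d-1}dI_*=\langle y,z_*\rangle-\|z_*\|^2.$$
Combining this with $I_*\le\langle y,z_*\rangle-\frac12\|z_*\|^2$ gives $\langle y,z_*\rangle\le\frac{d+1}2\|z_*\|^2$. Both inequalities of (iii) now follow from (S). The first one, for small $\varepsilon$, forces a droplet. ∎

### 5.3 Universal curve – Theorem 5

The constant $w_*$ is finite because some $m_q$ is positive, and it is positive by (9). By dilation, the infimum of $I(u)$ subject to $z(u)=z\ge0$ is $w_*z^{(d-1)/d}$. Values $z\notin[0,y]$ are never optimal. Setting $z=\lambda y$ gives the formula for $J(y)$, and the condition $y\in\mathcal G$ becomes $\Delta\le\Delta_c$. Thus (i) follows from Theorem 4(ii).

(ii) The critical points of $\Phi_\Delta$ in $(0,1)$ solve $2\Delta\lambda^{1/d}(1-\lambda)=(d-1)/d$. There are at most two, and only the larger can be a local minimum. For $\Delta>\Delta_c$, it is the unique global minimizer $\lambda_\Delta$. By (15), every optimal profile has $z_*=\lambda_\Delta y$ and $I_*=w_*z_*^{(d-1)/d}$. Apply (S).

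(iii) By Proposition 2, $\tau_{10}$ is the support function of $W$. This set has nonempty interior, since otherwise thin slabs parallel to $W$ would contradict (9). Translating $W$ adds a linear function to $\tau_{10}$ and leaves $I$ unchanged. The Wulff theorem [14] therefore applies: for a set $A$ of finite positive volume and finite perimeter,
$$I(\mathbf 1_A)\ge d\,|W|^{1/d}|A|^{(d-1)/d},$$
with equality exactly for homothetic copies of $W$, up to null sets.

Since $v\mapsto v^{(d-1)/d}$ is strictly subadditive, an optimal profile has a single nonzero term. This term is the indicator of a copy $W'$ of $W$ with volume $\lambda_\Delta y/m_1$. By (S), the union of the droplets has the stated shape.

It remains to show that there is only one droplet. Let $\mathcal A_N$ be the set of skeletons in $\mathcal S_\Theta$ with at least two droplets of at least $\kappa L^d$ sites each. Suppose that its conditional probability does not tend to $0$. The class selected in Section 5.1 then has profile $\mathbf 1_{W'}$.

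Choose a compact convex set $F$ in the interior of $W'$ with $|W'\setminus F|\le\kappa/4$. For every $\eta\in\mathcal A_N$ in the selected class, two different droplets each occupy at least $\kappa L^d/2$ sites of $F_N$. The relative isoperimetric inequality in $F$ gives $|D(\eta)\cap F_N|\ge cL^{d-1}$. With this choice of $F$, Proposition 11 improves the right-hand side of (14) to $-J(y)-c_0c$, which contradicts Theorem 3. Together with Theorem 4(i), this completes the proof. ∎

## References

1. K. Binder and M. H. Kalos. "Critical clusters" in a supersaturated vapor: theory and Monte Carlo simulation. *J. Stat. Phys.* 22, 1980.
2. M. Biskup, L. Chayes, and R. Kotecký. On the formation/dissolution of equilibrium droplets. *Europhys. Lett.* 60, 2002.
3. M. Biskup, L. Chayes, and R. Kotecký. Critical region for droplet formation in the two-dimensional Ising model. *Comm. Math. Phys.* 242, 2003.
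4. T. Bodineau. The Wulff construction in three and more dimensions. *Comm. Math. Phys.* 207, 1999.
5. T. Bodineau, D. Ioffe, and Y. Velenik. Rigorous probabilistic analysis of equilibrium crystal shapes. *J. Math. Phys.* 41, 2000.
6. T. Bodineau and E. Presutti. Surface tension and Wulff shape for a lattice model without spin flip symmetry. *Ann. Henri Poincaré* 4, 2003.
7. C. Borgs and J. Z. Imbrie. A unified approach to phase diagrams in field theory and statistical mechanics. *Comm. Math. Phys.* 123, 1989.
8. A. Braides, S. Conti, and A. Garroni. Density of polyhedral partitions. *Calc. Var. Partial Differential Equations* 56, 2017.
9. E. A. Carlen, M. C. Carvalho, R. Esposito, J. L. Lebowitz, and R. Marra. Droplet minimizers for the Gates–Lebowitz–Penrose free energy functional. *Nonlinearity* 22, 2009.
10. R. Cerf and Á. Pisztora. On the Wulff crystal in the Ising model. *Ann. Probab.* 28, 2000; Phase coexistence in Ising, Potts and percolation models. *Ann. Inst. H. Poincaré Probab. Statist.* 37, 2001.
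11. R. L. Dobrushin, R. Kotecký, and S. Shlosman. *Wulff Construction: A Global Shape from Local Interaction.* Amer. Math. Soc., 1992.
12. R. L. Dobrushin and S. Shlosman. Large and moderate deviations in the Ising model. *Adv. Soviet Math.* 20, 1994.
13. R. L. Dobrushin and B. Tirozzi. The central limit theorem and the problem of equivalence of ensembles. *Comm. Math. Phys.* 54, 1977.
14. I. Fonseca and S. Müller. A uniqueness proof for the Wulff theorem. *Proc. Roy. Soc. Edinburgh Sect. A* 119, 1991.
15. S. Friedli and Y. Velenik. *Statistical Mechanics of Lattice Systems.* Cambridge Univ. Press, 2017.
16. D. Ioffe and R. H. Schonmann. Dobrushin–Kotecký–Shlosman theorem up to the critical temperature. *Comm. Math. Phys.* 199, 1998.
17. R. Kotecký and D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.* 103, 1986.
18. F. Maggi. *Sets of Finite Perimeter and Geometric Variational Problems.* Cambridge Univ. Press, 2012.
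19. A. P. Morse. Perfect blankets. *Trans. Amer. Math. Soc.* 61, 1947.
20. A. V. Nagaev. Integral limit theorems taking large deviations into account when Cramér's condition does not hold, I and II. *Theory Probab. Appl.* 14, 1969.
21. S. A. Pirogov and Ya. G. Sinai. Phase diagrams of classical lattice systems. *Theoret. and Math. Phys.* 25, 1975, and 26, 1976.
22. M. Zahradník. An alternate version of Pirogov–Sinai theory. *Comm. Math. Phys.* 93, 1984.
23. J. Zierenberg and W. Janke. Exploring different regimes in finite-size scaling of the droplet condensation-evaporation transition. *Phys. Rev. E* 92, 2015.
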